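\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{theorem}{section}\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}\newcommand{\F}{\mathbb{F}}
\newcommand{\mfa}{\mathfrak{a}}\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfd}{\mathfrak{d}}\newcommand{\calP}{\mathcal{P}}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Disc}{Disc}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Class Groups in Subexponential Time]{Class Groups of Number Fields of Given Degree in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

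\begin{abstract}
Let $K$ be a number field of fixed degree and absolute discriminant $\Delta$, and put $L=\exp\sqrt{\log\Delta\log\log\Delta}$. We show that the class group and regulator of $K$ can be computed and certified in expected time $L^{1.013+o(1)}$. No smoothness heuristic is used, and the Generalized Riemann Hypothesis is replaced by the recent zero-free half-plane of OpenAI and Liu. The exponent is smaller than those previously obtained under GRH, even for quadratic fields.

As an application, we count the cubic fields of a given fundamental discriminant in expected time $L^{1+o(1)}$. Here a reflection argument makes the zero-free half-plane unnecessary.
\end{abstract}
\maketitle

\section{Introduction}
A central problem of computational number theory is to determine the \emph{class group and regulator} of a number field $K$. Write $\Delta=|\Disc(K)|$ and
\[
L=\exp\sqrt{\log\Delta\,\log\log\Delta}.
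\]
In 1989 Hafner and McCurley \cite{HM} proved, under the Generalized Riemann Hypothesis (GRH), that imaginary quadratic class groups can be computed in expected time $L^{\sqrt2+o(1)}$. Vollmer \cite{V1,V2} lowered the exponent to $3/\sqrt8$ for quadratic fields, again under GRH.

Buchmann \cite{Bu} extended the method to fields of any fixed degree, and Cohen, Diaz y Diaz, and Olivier \cite{CDO} made it practical. Besides GRH, its analysis assumes that the reduced ideals met by the algorithm are smooth about as often as random ones. Heuristics of this kind also underlie the later work of Biasse and Fieker \cite{BF} and G\'elin \cite{Ge}. They were removed by de Boer, Pellet-Mary, and Wesolowski \cite{BPW}, whose algorithm needs only GRH, applies in all degrees, and takes time $L^{O(1)}$ when the degree is fixed.

For the related problem of factoring an integer $\Delta$, Lenstra and Pomerance \cite{LP} proved the bound $L^{1+o(1)}$ with no hypothesis at all. It is natural to ask how close to this one can come for class groups.

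In this paper we reach the exponent $1.013$ in every fixed degree. Our analytic input is the quasi-Riemann hypothesis, established in 2026 preprints by OpenAI \cite{OAI} over $\Q$ and $\Q(\sqrt{-3})$, and by Liu \cite{Liu} over all number fields. Other consequences for class groups were drawn by Frei, Sofos, and Widmer \cite{FSW}.

That theorem supplies small prime ideals, but the running time needs two further arguments. First, we use Poisson summation to prove that ideals of norm about $\sqrt\Delta$, drawn from a random ideal lattice, are smooth as often as the heuristics predict. Second, we show that a sparse set of relations generates all relations, and that the answer can then be extracted at the cost of matrix multiplication.

\subsection{An application}
Let $D$ be a fundamental discriminant. Cohen and Thorne \cite{CT} expressed the Dirichlet series counting cubic fields with quadratic resolvent $\Q(\sqrt D)$ as a finite sum of Euler products. The number of these products, like the number of cubic fields of discriminant $D$, is determined by the $3$-rank of the class group of $\Q(\sqrt D)$. We compute this rank in time $L^{1+o(1)}$. Following an idea of Ellenberg and Venkatesh \cite{EV}, we work in whichever of $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$ has many small split primes, so that this result is independent of \cite{OAI,Liu}.

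\medskip\noindent
{\bf Outline of the paper.} Section \ref{sec_results} states the theorems. Section \ref{sec_prelim} treats small primes, smooth ideals, and the Arakelov class group. In Section \ref{sec_proof} we prove the main theorem, and in Section \ref{sec_cubic} we turn to ranks and cubic fields.

\section{Statement of Results}\label{sec_results}
Fix an integer $d\ge2$. A field $K$ of degree $d$ is \emph{given} by the multiplication table of a basis of its ring of integers, with entries of size $\Delta^{O(1)}$. Any reduced basis has this property. Time is measured in bit operations.

\begin{definition}
Fix $\omega\in(2,3]$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ ring operations, and put
\[
c_\omega=\frac{\omega}{2\sqrt{\omega-1}}.
\]
One may take $\omega=2.373$ \cite{LG}, and then $c_\omega<1.013$.
\end{definition}

\begin{theorem}\label{thm_main}
There is a probabilistic algorithm which, given a number field $K$ of degree $d$, computes the invariant factors of $\Cl(K)$, and the regulator of $K$ to within $1/\Delta$. Its output is always correct, and its expected running time is at most $L^{c_\omega+o(1)}$.
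\end{theorem}

The following table compares exponents of $L$.

\bigskip
\centerline{
\begin{tabular}{|c||c|c|c|}
\hline
Source & Fields & Assumptions & Exponent\\
\hline\hline
\cite{HM} & imaginary quadratic & GRH & $1.415$\\ \hline
\cite{V1,V2} & quadratic & GRH & $1.061$\\ \hline
\cite{Bu} & fixed degree & GRH, heuristics & $1.7$\\ \hline
\cite{BPW} & fixed degree & GRH & $O(1)$\\ \hline
Theorem \ref{thm_main} & fixed degree & none (uses \cite{Liu}) & $1.013$\\ \hline
\end{tabular}}
\bigskip

For a prime $\ell$, let $\rk_\ell(K)$ denote the $\ell$-rank of $\Cl(K)$.

\begin{theorem}\label{thm_rank}
Fix a prime $\ell$. There is a probabilistic algorithm which, given $K$ of degree $d$, computes $\rk_\ell(K)$ in expected time at most $L^{1+o(1)}$, with error probability $o(1)$. For $d=2$ and $\ell=3$ this holds independently of \cite{OAI,Liu}.
\end{theorem}

\begin{remarks}\hfill
\begin{enumerate}
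\item For fundamental $D\ne1$ there are $(3^t-1)/2$ cubic fields of discriminant $D$, where $t=\rk_3(\Q(\sqrt D))$. Theorem \ref{thm_rank} therefore counts them.
\item We use the preprint \cite{Liu} as a black box, and only through Proposition \ref{prop_analytic}. The step from GRH to a zero-free half-plane in that proposition is standard. Our contribution is the analysis in Sections \ref{sec_proof} and \ref{sec_cubic}.
\item Theorem \ref{thm_main} falls short of the factoring exponent $1$, which it would reach if the exponent of matrix multiplication were $2$. Unlike \cite{BPW}, it says nothing when the degree grows.
\end{enumerate}
\end{remarks}

\section{Preliminaries}\label{sec_prelim}
Implied constants may depend on $d$, and $o(1)$ denotes an explicit function of $\Delta$ tending to $0$. We assume that $\Delta$ is large, since the finitely many remaining fields can be handled by any method. We call a quantity \emph{polylogarithmic} if it is $(\log\Delta)^{O(1)}$; it is then $L^{o(1)}$.

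Let $h$, $R$, $w$, and $r$ be the class number, regulator, number of roots of unity, and unit rank of $K$. We use the classical bounds
\begin{equation}\label{eq_hR}
1\ll R\le hR\ll\sqrt\Delta\,(\log\Delta)^{d-1},
\end{equation}
and the fact that at most $\tau_d(m)$ ideals have norm $m$.

\subsection{Small primes and smooth ideals}
Fix $a\in[1/3,1/2]$ and put
\[
J=\lfloor a\log_2L\rfloor,\qquad y=2^J,\qquad \delta=1/\log\log\Delta.
\]
An integral ideal is \emph{smooth} if all its prime factors have norm at most $y$.

\begin{definition}
An integer $j\in[(1-\delta)J,J]$ is \emph{good} if $K$ has at least $2^j/(20j)$ prime ideals with norm in $(2^{j-1},2^j]$. The field $K$ is \emph{rich} if there are at least $\delta J/3$ good integers.
\end{definition}

\begin{theorem}[Liu {\cite[\S\S17, 19]{Liu}}]\label{thm_liu}
There is a constant $B\in[1/2,1)$ such that no Hecke $L$-function of finite order, over any number field, vanishes in $\operatorname{Re}s>B$.
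\end{theorem}

\begin{proposition}\label{prop_analytic}
Put $x_0=(\log\Delta)^{3/(1-B)}$.
\begin{enumerate}
\item The prime ideals of norm at most $x_0$ generate $\Cl(K)$.
\item The field $K$ is rich.
\item One can compute $hR$ to within a factor $1.1$ in polylogarithmic time.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be a character of $\Cl(K)$. By Theorem \ref{thm_liu} and the functional equation, the nontrivial zeros of $L(s,\chi)$ have real part in $[1-B,B]$. The truncated explicit formula (see \cite{LO} and \cite[\S2]{FSW}) gives
\begin{equation}\label{eq_pnt}
\sum_{N\mfa\le x}\chi(\mfa)\Lambda(\mfa)=1_{\chi=1}\,x+O\big(x^B(\log\Delta x)^2\big).
\end{equation}
If $\chi\neq1$ were trivial on all primes of norm at most $x_0$, the sums for $\chi$ and for $1$ would agree at $x=x_0$, contradicting \eqref{eq_pnt}. This proves (1). The case $\chi=1$ shows that every integer in $[(1-\delta)J,J]$ is good, which proves (2).

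For (3), put $\Lambda_K(m)=\sum_{N\mfa=m}\Lambda(\mfa)$. The logarithm of the residue of $\zeta_K$ at $1$ is
\[
\sum_{m\ge2}\frac{\Lambda_K(m)-\Lambda(m)}{m\log m}.
\]
By \eqref{eq_pnt} for $K$ and for $\Q$, the terms with $m>x_0$ contribute $o(1)$. The other terms, as well as $w$ and the signature, can be computed in polylogarithmic time. Now apply the class number formula.
\end{proof}

Let $\Psi(Y)$ be the number of smooth ideals of norm at most $Y$. The next estimate is of the same type as those in \cite[\S6]{LP}.

\begin{lemma}\label{lem_smooth}
If $K$ is rich and $Y=\Delta^{1/2+o(1)}$, then $\Psi(Y)\ge YL^{-1/(4a)-o(1)}$.
\end{lemma}

\begin{proof}
Put $t=\log_2Y/J$ and $t_0=\lfloor t\rfloor-\lceil5/\delta\rceil$. Then
\begin{equation}\label{eq_t}
t\log t\sim\frac{\log L}{4a},\qquad \log J\sim\log t.
\end{equation}
Let $j_-$ and $j_+$ be the least and greatest good integers, so that $\delta J/4\le j_+-j_-\le\delta J$.

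Choose any good $j_1,\dots,j_{t_0}$, and put $T=\log_2Y-\sum j_i\ge5J/\delta$. Append $\lfloor T/j_-\rfloor\ge4/\delta$ copies of $j_-$. By changing these to $j_+$ one at a time, we reach a sequence whose sum lies in $[\log_2Y-\delta J,\log_2Y]$. Its length is at most $t_1=\lfloor t/(1-\delta)\rfloor$.

For each term $j$ choose a prime ideal with norm in $(2^{j-1},2^j]$. The product is smooth of norm at most $Y$, and each ideal arises at most $t_1!$ times. Hence
\[
\Psi(Y)\ge\frac{(\delta J/3)^{t_0}}{(20J)^{t_1}\,t_1!}\,Y2^{-\delta J}.
\]
Since $t_1-t_0=o(t)$ and $\log(1/\delta)=o(\log t)$, the lemma follows from \eqref{eq_t}.
\end{proof}

\subsection{The Arakelov class group}
We follow Schoof \cite{Sch}. Give $K\otimes\R$ the norm $|z|^2=\sum_\sigma|z_\sigma|^2$, summed over the $d$ complex embeddings. Let $H$ be the space of real vectors $(u_v)$, indexed by the infinite places, with $\sum[K_v:\R]u_v=0$. We identify $H$ with $\R^r$ using all but one of the coordinates $[K_v:\R]u_v$. For $\alpha\in K^\times$ put
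\[
\Log\alpha=\big(\log|\alpha_v|-\tfrac1d\log|N\alpha|\big)_v\in H.
\]
The units then map to a lattice of covolume $R$.

Let $\calP$ be the group of pairs $(\mfa,u)$, with $\mfa$ a fractional ideal and $u\in H$, modulo the pairs $((\alpha),-\Log\alpha)$. It is compact, of volume $hR$. To $x=(\mfa,u)$ we attach the lattice
\[
\Lambda_x=(N\mfa)^{-1/d}e^u\mfa\subset K\otimes\R,
\]
of covolume $\sqrt\Delta$. A nonzero $\lambda\in\Lambda_x$ comes from some $\beta\in\mfa$, and we put
\[
\mfb(\lambda)=\beta\mfa^{-1},\qquad u(\lambda)=u+\Log\beta.
\]
The ideal $\mfb(\lambda)$ is integral, and $|\lambda|=(N\mfb(\lambda))^{1/d}|e^{u(\lambda)}|$. Equivalent pairs give lattices related by an isometry preserving $\mfb(\lambda)$ and $u(\lambda)$. Unfolding over the units gives, for $f\ge0$,
\begin{equation}\label{eq_unfold}
\int_\calP\ \sum_{0\ne\lambda\in\Lambda_x}f\big(\mfb(\lambda),u(\lambda)\big)\,dx=w\sum_\mfb\int_Hf(\mfb,u)\,du.
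\end{equation}

Arithmetic in $\calP$ is fast \cite[\S10]{Sch}, as we recall. Given a pair of polylogarithmic size, the LLL algorithm finds a nonzero $\lambda$ with $|\lambda|\ll\Delta^{1/2d}$. The equivalent pair $(\mfb(\lambda)^{-1},u(\lambda))$ has $N\mfb(\lambda)\ll\sqrt\Delta$ and $|u(\lambda)|\ll\log\Delta$.

Now take a pair $(\prod\mfa_i^{e_i},u)$ with polylogarithmically many integral ideals $\mfa_i$, where $N\mfa_i$, $e_i$, and $u$ have size $\Delta^{O(1)}$. Repeated doubling and reduction produce a reduced equivalent pair in polylogarithmic time. The element of $K^\times$ giving the equivalence is obtained exactly, as a \emph{short power product}: it has polylogarithmically many factors, whose bases and exponents have polylogarithmic length. Its logarithm can be evaluated to $b$ bits in time $b^{1+o(1)}L^{o(1)}$, so rounding errors do not accumulate.

\subsection{Algorithms quoted from the literature}
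We use the following results. In (A1)--(A4), $n\le\Delta$ and the input integers have size $\Delta^{O(1)}$.
\begin{itemize}
\item[(A1)] The prime factors up to $n$ of $n$ given integers can all be found in time $nL^{o(1)}$ (Bernstein \cite{Be}).
\item[(A2)] The determinant of an $n\times n$ integer matrix, and the rational solution of a nonsingular $n\times n$ system, can be found without error in expected time $n^\omega L^{o(1)}$ (Storjohann \cite{St2}).
\item[(A3)] The Smith form of an $m\times n$ matrix over $\Z/N\Z$, with $m\ge n$, can be found in time $mn^{\omega-1}L^{o(1)}$ (Storjohann \cite{St1}).
\item[(A4)] The rank of a matrix over $\F_\ell$ with at most $n$ rows, columns, and nonzero entries can be found in time $n^2L^{o(1)}$, with error probability $o(1)$ (Wiedemann \cite{Wi}).
\item[(A5)] A uniformly random integer in $[1,N]$ can be generated, together with its factorization, in expected time $(\log N)^{O(1)}$ (Bach \cite{Ba}, Kalai \cite{Ka}).
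\end{itemize}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}
The outline is that of \cite{HM,Bu}, with randomization in $\calP$ as in \cite{BPW}. Theorem \ref{thm_liu} is not used before Section \ref{sec_end}.

\subsection{Smooth vectors in random ideal lattices}
Put $Z=L^2\sqrt\Delta$ and $s_0=Z^{1/d}$. A \emph{draw} from $x\in\calP$ consists of choosing $s$ uniformly in $[s_0,2s_0]$, and then $\lambda$ uniformly among the vectors of $\Lambda_x$ with $|\lambda|\le s$. The draw \emph{succeeds} if $\lambda\ne0$ and $\mfb(\lambda)$ is smooth.

A draw can be simulated exactly in expected polylogarithmic time. Given an LLL-reduced basis $b_1,\dots,b_d$, sample integer coordinates from a box $|c_i|\le Cs_0/|b_i|$ which contains the ball of radius $2s_0$, and reject until $|\lambda|\le s$. As $d$ is fixed, a positive proportion of the box has $|\lambda|\le s_0$. The digits of random real numbers are generated only when needed. Because $s$ is random, the comparison for a given candidate needs more than $b$ bits with probability $O(2^{-b})$.

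The difficulty is that a skew lattice has far more short vectors than its covolume suggests. If the smooth ideals were concentrated in such lattices, they would rarely be drawn. We rule this out using the Riemann--Roch formula of van der Geer and Schoof \cite{GS}, which is Poisson summation on $\Lambda_x$.

\begin{proposition}\label{prop_draw}
Let $K$ be rich. A draw from a uniformly random $x\in\calP$ succeeds with probability
\begin{equation}\label{eq_rho}
\rho\ge\frac{\sqrt\Delta}{hR}\,L^{-1/(4a)-o(1)}\ge L^{-1/(4a)-o(1)}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mfd$ be the different. If $x=(\mfa,u)$, the dual of $\Lambda_x$ is isometric to $\Delta^{-1/d}\Lambda_{x'}$, where $x'=((\mfa\mfd)^{-1},-u)$. Poisson summation gives
\begin{equation}\label{eq_poisson}
\theta(x):=\sum_{\lambda\in\Lambda_x}e^{-\pi|\lambda|^2/s_0^2}=L^2\big(1+E(x)\big),
\end{equation}
where
\[
E(x)=\sum_{0\ne\lambda\in\Lambda_{x'}}e^{-\pi(Z/\Delta)^{2/d}|\lambda|^2}\ge0.
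\]
Define
\begin{equation}\label{eq_F}
F(t)=\int_He^{-\pi t^{2/d}|e^u|^2}du\ll(1+|\log t|)^re^{-t^{2/d}}.
\end{equation}
The map $x\mapsto x'$ preserves measure, so \eqref{eq_unfold} gives
\[
\int_\calP E(x)\,dx\le w\sum_m\tau_d(m)F(mZ/\Delta)\le(\Delta/Z)L^{o(1)}.
\]

Let $\nu(x)$ count the nonzero $\lambda\in\Lambda_x$ with $|\lambda|\le s_0$ and $\mfb(\lambda)$ smooth. When $E(x)>1$ we have $\nu(x)\le e^\pi\theta(x)\le2e^\pi L^2E(x)$. Therefore
\begin{equation}\label{eq_skew}
\int_{E>1}\nu(x)\,dx\le L^2(\Delta/Z)L^{o(1)}=ZL^{-2+o(1)}.
\end{equation}
On the other hand, for a small constant $c>0$, the conditions $N\mfb(\lambda)\le cZ$ and $|u(\lambda)|\le1$ imply $|\lambda|\le s_0$. By \eqref{eq_unfold} and Lemma \ref{lem_smooth},
\[
\int_\calP\nu(x)\,dx\gg\Psi(cZ)\ge ZL^{-1/(4a)-o(1)}.
\]
Since $1/(4a)<2$, \eqref{eq_skew} shows that the same lower bound holds for the integral over $E\le1$. On that set, $\Lambda_x$ has at most $e^{4\pi}\theta(x)\ll L^2$ vectors of length at most $2s_0$. Thus
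\[
\rho\gg\frac1{L^2hR}\int_{E\le1}\nu(x)\,dx.
\]
This is the first inequality of \eqref{eq_rho}, and the second follows from \eqref{eq_hR}.
\end{proof}

\subsection{Construction of the relations}\label{sec_rel}
Suppose that $K$ is rich, and that we have integral ideals $\mfa_1,\dots,\mfa_k$ of norm $\Delta^{O(1)}$ which generate $\Cl(K)$, with $k$ polylogarithmic. Let $\mfa_{k+1},\dots,\mfa_n$ be all the prime ideals of norm at most $y$; some may repeat earlier entries. Then $n=L^{a+o(1)}$, and the list is found in expected time $L^{a+o(1)}$.

Write $\mfa^e=\prod\mfa_i^{e_i}$. The homomorphism
\[
\phi:\Z^n\times H\to\calP,\qquad(e,u)\mapsto(\mfa^e,u)
\]
is surjective. Its kernel $U$ is a lattice of covolume $hR$ in $\R^{n+r}$, and consists of the \emph{relations} $(e,-\Log\alpha)$ with $\mfa^e=(\alpha)$. The projection $\Gamma\subset\Z^n$ of $U$ satisfies $\Z^n/\Gamma\simeq\Cl(K)$.

For $i>k$, let $A_i$ be the group of $(e,u)$ with $e$ supported on $\{1,\dots,k,i\}$, and put $U_i=U\cap A_i$.

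\begin{lemma}\label{lem_Ui}
Each $U_i$ has rank at most $k+d$, and $U=\sum_{i>k}U_i$. In the supremum norm, every point of $A_i$ is within $\Delta$ of $U_i$, and $U_i$ is generated by vectors of norm at most $3\Delta$.
\end{lemma}

\begin{proof}
The rank is $k+1+r$. Since $\mfa_1,\dots,\mfa_k$ generate $\Cl(K)$, the group $U_i$ contains a vector with $e_i=1$. Subtracting such vectors from any element of $U$ leaves one with $e$ supported on $\{1,\dots,k\}$, and this lies in every $U_i$.

Modulo $U_i$ we can reduce $e$ modulo $h$, and then reduce $u$ modulo the unit lattice. Nonzero vectors of the unit lattice have length $\gg1$, so by Minkowski's second theorem its covering radius is $\ll R$. The distance bound now follows from \eqref{eq_hR}. Finally, join any element of $U_i$ to $0$ by steps of length at most $1$ in $A_i$, and replace each intermediate point by a nearby point of $U_i$.
\end{proof}

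An \emph{$i$-trial} consists of choosing $z=(e,u)$ uniformly among the points of $A_i$ with all coordinates in $[0,\Delta^{10})$, and making a draw from $\phi(z)$. If the draw succeeds, write $\mfb(\lambda)=\mfa^v$ with $v$ supported on $\{k+1,\dots,n\}$. If $\lambda$ comes from $\beta\in\mfa^e$, then $(\beta)=\mfa^{e+v}$, and we obtain the relation
\begin{equation}\label{eq_rel}
(e+v,-\Log\beta)=z+z',\qquad z'=(v,-u(\lambda)).
\end{equation}
It has polylogarithmically many nonzero coordinates, each of size $\Delta^{O(1)}$, and $\beta$ is known as a short power product. The law of the outcome (failure, or the value of $z'$) depends on $z$ only through $\phi(z)$.

\begin{lemma}\label{lem_trial}
An $i$-trial succeeds with probability at least $L^{-1/(4a)-o(1)}$. If $U'$ is a subgroup of $U$ not containing $U_i$, then, conditional on success, the relation lies outside $U'$ with probability at least $1/3$.
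\end{lemma}

\begin{proof}
By Lemma \ref{lem_Ui}, all but a proportion $\Delta^{-8}$ of the box is tiled by translates of a fundamental domain for $U_i$. So $\phi(z)$ is within $\Delta^{-8}$ of uniform in total variation, and Proposition \ref{prop_draw} gives the first claim.

Choose $g\in U_i\setminus U'$ of norm at most $3\Delta$. The laws of $z$ and $z+g$ differ by at most $\Delta^{-8}$. Since $\phi(z+g)=\phi(z)$, so do their joint laws with the outcome. At most one of $z+z'$ and $z+g+z'$ lies in $U'$, so
\[
2\Pr(\text{success and }z+z'\in U')\le\Pr(\text{success})+\Delta^{-8}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop_rel}
In expected time $L^{a+1/(4a)+o(1)}$ one can find $nL^{o(1)}$ relations of the form \eqref{eq_rel} which generate $U$ with probability $1-o(1)$.
\end{proposition}

\begin{proof}
In one \emph{round}, we take each $i>k$ in turn and record the relation from the first successful $i$-trial. We perform $2t_2$ rounds, where $t_2=\lceil12(k+d)\log\Delta\rceil$. Trials are run in batches of $y$, and the norms $N\mfb(\lambda)$ are treated by (A1). A relation then costs $(y+L^{1/(4a)})L^{o(1)}$ on average. As $a\le1/(4a)$, this gives the running time.

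Fix a prime $p$. At any moment, let $U'$ be generated by $pU$ and the relations found so far, and call $i$ \emph{open} if $U_i\not\subset U'$. Let $\kappa_t$ be the dimension of $U/U'$ over $\F_p$ after $t$ rounds. By Lemma \ref{lem_Ui}, at least $\kappa_{t+1}/(k+d)$ indices are open at the end of round $t+1$, and each of these was open at its turn. By Lemma \ref{lem_trial}, every index that is open at its turn lowers the dimension with conditional probability at least $1/3$. Hence
\[
\mathbb E(\kappa_t-\kappa_{t+1})\ge\frac{\mathbb E\,\kappa_{t+1}}{3(k+d)}.
\]
Thus, whatever relations have been found before, $t_2$ further rounds give $U'=U$ with probability at least $1-1/\Delta$.

Apply this to the first $t_2$ rounds with $p=2$. With probability $1-o(1)$ their relations span a subgroup of finite index. By Hadamard's inequality and \eqref{eq_hR} the index is $\Delta^{O(n)}$, so it has $O(n\log\Delta)$ prime factors. Now apply the same bound to the remaining rounds, for each of these primes.
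\end{proof}

\subsection{The linear algebra}\label{sec_end}
Take $a=1/(2\sqrt{\omega-1})$, so that
\[
a+\frac1{4a}=\omega a=c_\omega.
\]
By Proposition \ref{prop_analytic}, $K$ is rich, and the primes of norm at most $x_0$ may serve as $\mfa_1,\dots,\mfa_k$. Write the relations of Proposition \ref{prop_rel} as the rows of a matrix $(A\mid T)$, where $A$ has $n$ integer columns and $T$ has $r$ real columns.

A \emph{sample} is a list of $n+r$ independent random sums of relations, each relation being included with probability $1/2$. It forms a square matrix
\[
M=\begin{pmatrix}A'&T'\\A''&T''\end{pmatrix},
\]
where $A'$ is $n\times n$. We always have
\begin{equation}\label{eq_det}
\det A'=\mu h,\qquad\det M=\mu'hR,
\end{equation}
with integers $\mu,\mu'$ of size $\Delta^{O(n)}$. We take $2\lceil(\log\Delta)^2\rceil$ samples and discard those with $\det A'=0$. Let $h^*\ge0$ generate the subgroup of $\Z$ spanned by the remaining $\det A'$, and let $G\ge0$ generate the subgroup of $\R$ spanned by the corresponding $\det M$.

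\begin{lemma}\label{lem_gcd}
One can compute $h^*$, and $G$ to $n$ bits after the binary point, in expected time $n^\omega L^{o(1)}$. If the relations generate $U$, then $h^*=h$ and $G=hR$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Evaluate $T$ to $Cn\log\Delta$ bits, with $C$ a large constant, in time $n^2L^{o(1)}$. By treating each binary digit of $T$ as a separate column, we can form a sample by matrix multiplication in time $n^\omega L^{o(1)}$. By (A2) we find $\det A'$ and the $r$ rows of $A''A'^{-1}$ within the same bound. We then approximate
\[
\det M=\det A'\cdot\det(T''-A''A'^{-1}T').
\]
By \eqref{eq_det} and \eqref{eq_hR}, for large $C$ this decides which $\det M$ vanish. Continued fractions recover the ratios of the others exactly, in time $n^2L^{o(1)}$, and these determine $G$.

Suppose now that the relations generate $U$, and let $p$ be prime. A random sum lies in a given subspace of $U/pU$ of codimension $j$ with probability at most $2^{-j}$. To see this, choose $j$ relations independent modulo the subspace, and condition on the other choices. Consequently, with probability at least
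\[
\prod_{j\ge1}(1-2^{-j})^2>\frac1{13},
\]
the first $n$ rows project to a basis of $\Gamma/p\Gamma$ and all $n+r$ rows form a basis of $U/pU$. In that case $p\nmid\mu\mu'$.

Taking $p=2$, we see that with probability $1-o(1)$ some sample in the first half has $\mu\mu'\ne0$. This integer has $O(n\log\Delta)$ prime factors. With probability $1-o(1)$, each of them fails to divide $\mu\mu'$ for some sample in the second half.
\end{proof}

We can now finish the proof. The number $G$ is always an integer multiple of $hR$, so Proposition \ref{prop_analytic}(3) decides whether $G=hR$. We start again unless $G=hR$ and $0<h^*\le\Delta$. By Proposition \ref{prop_rel} and Lemma \ref{lem_gcd}, an attempt passes this test with probability $1-o(1)$.

If it passes, the relations span a sublattice of $U$ of full rank whose covolume divides $G=hR$. They therefore generate $U$, and the rows of $A$ generate $\Gamma$. Since $h\mid h^*$, we have
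\[
\Cl(K)\simeq\Z^n/(\Gamma+h^*\Z^n),
\]
and (A3) gives the invariant factors of this group. Finally $R=G/h$. The output is thus always correct, and the expected total time is $L^{c_\omega+o(1)}$. \qed

\section{Ranks of Class Groups and Cubic Fields of Given Discriminant}\label{sec_cubic}
We now prove Theorem \ref{thm_rank}. Take $a=1/2$, so that Proposition \ref{prop_rel} takes time $L^{1+o(1)}$ and the matrix $A$ has $L^{1/2+o(1)}$ nonzero entries. If the relations generate $U$, then
\begin{equation}\label{eq_rank}
\rk_\ell(K)=n-\rank(A\bmod\ell).
\end{equation}
Proposition \ref{prop_analytic} and (A4) now give the first assertion. For the second we must obtain generators and richness without Theorem \ref{thm_liu}.

\begin{lemma}\label{lem_gen}
If $K$ is rich, then in expected time $L^{1+o(1)}$ one can find polylogarithmically many integral ideals of norm $\Delta^{O(1)}$ which generate $\Cl(K)$ with probability $1-o(1)$.
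\end{lemma}

\begin{proof}
Let $C'$ be a proper subgroup of $\Cl(K)$. By \eqref{eq_poisson}, we have $\theta(x)-1\ge L^2-1$ for every $x$. Integrate this over the $x$ whose ideal class is outside $C'$. By \eqref{eq_unfold},
\[
\sum_{[\mfb]\notin C'}F(N\mfb/Z)\gg L^2hR\ge ZL^{-1/2-o(1)},
\]
where the last step uses $\rho\le1$ in \eqref{eq_rho}.

Put $Z'=Z(\log\Delta)^d$. By \eqref{eq_F}, at least $Z'L^{-1/2-o(1)}$ ideals with class outside $C'$ have norm at most $Z'$. Since $\sum_{m\le Z'}\tau_d(m)^2\le Z'L^{o(1)}$, Cauchy's inequality shows that they have at least $Z'L^{-1-o(1)}$ distinct norms. So with probability at least $L^{-1-o(1)}$, a random integer $m\le Z'$ is divisible by a prime ideal with class outside $C'$.

Chains of subgroups of $\Cl(K)$ have length $O(\log\Delta)$. Hence the prime ideals dividing $L^{1+o(1)}$ integers supplied by (A5) generate $\Cl(K)$ with probability $1-o(1)$. A random subproduct of a generating set avoids a given proper subgroup with probability at least $1/2$. We take $\lceil(\log\Delta)^2\rceil$ such subproducts, reducing after each multiplication.
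\end{proof}

Let $D\ne1,-3$ be fundamental, and define $L$, $J$, and $\delta$ using $\Delta=|D|$. The absolute discriminants of $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$ differ by a factor $3$, so all our estimates hold for both fields with these same parameters.

Every odd prime $p\equiv2\pmod3$ not dividing $D$ splits in exactly one of the two fields. By the prime number theorem modulo $3$, each integer in $[(1-\delta)J,J]$ is therefore good for at least one of them. So one field is rich, and we can identify it in time $L^{1/2+o(1)}$ by listing primes. Call it $K$, and call the other field $K^*$. Lemma \ref{lem_gen}, Proposition \ref{prop_rel}, and \eqref{eq_rank} give $\rk_3(K)$.

It remains to find $\rk_3(K^*)$. Let $S_3(K)$ be the group of $\alpha\in K^\times/K^{\times3}$ for which $(\alpha)$ is the cube of an ideal. As in the proof of Scholz's theorem \cite[\S10.2]{Wa}, Kummer theory identifies $\operatorname{Hom}(\Cl(K^*),\Z/3\Z)$ with the subgroup of $\alpha\in S_3(K)$ for which $K(\sqrt{-3},\sqrt[3]\alpha)/K(\sqrt{-3})$ is unramified above $3$. This last condition is the vanishing of a homomorphism
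\[
\psi:(K\otimes\Q_3)^\times\to\F_3^b,\qquad b=O(1),
\]
which depends only on the algebra $K\otimes\Q_3$. There are four such algebras, so $\psi$ can be tabulated once and for all. It can then be evaluated on a short power product in polylogarithmic time.

The map $(e,-\Log\alpha)\mapsto\alpha$ identifies the kernel of $U/3U\to\F_3^n$ with $S_3(K)$. It is surjective because the $\mfa_i$ generate $\Cl(K)$. It is injective because $\alpha=\gamma^3$ forces $(\gamma)=\mfa^{e/3}$. Let $A^+$ be obtained from $A\bmod3$ by appending $\psi(\beta)$ to the row of each relation \eqref{eq_rel}. If the relations generate $U$, then
\[
\rk_3(K^*)=\dim\ker\big(U/3U\to\F_3^n\oplus\F_3^b\big)=n+r-\rank(A^+).
\]
The matrix $A^+$ is as sparse as $A$, so (A4) computes its rank in time $L^{1+o(1)}$. \qed

\end{document}
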